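# Stability of convex surfaces: the optimal exponent in Cohn-Vossen's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a homeomorphism between the boundaries of two convex bodies in $\mathbb R^n$, $n\ge3$, changes intrinsic distances by at most $\varepsilon$. We prove that it is within $C\varepsilon^{1/2}\log^k(1/\varepsilon)$ of an isometry of $\mathbb R^n$, where $C$ depends only on $n$ and on the diameter and inradius of one body. The exponent $1/2$ is optimal. The previous exponent, due to Volkov for $n=3$, was $1/24$. We also improve Volkov's estimate with a constant independent of the inradius. That argument contains a short proof of Pogorelov's rigidity theorem.

## 1. Introduction

Let $K_0,K_1\subset\mathbb R^n$, $n\ge3$, be compact convex sets with nonempty interior. Let $d_i$ be the path metric of $S_i=\partial K_i$. An *$\varepsilon$-isometry* is a homeomorphism $f:S_0\to S_1$ with
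$$|d_1(fx,fy)-d_0(x,y)|\le\varepsilon\qquad(x,y\in S_0).$$

**Previous results.** If $\varepsilon=0$, then $f$ extends to an isometry of $\mathbb R^n$. For $n=3$ this is due to Cauchy and Alexandrov for polytopes, to Cohn-Vossen and Herglotz for smooth surfaces, and to Pogorelov [Po] in general. For $n\ge4$ it is due to Sen'kin and Borisenko [Bo].

Connelly and Gortler [CG] proved that every triangulation of a convex polytope in $\mathbb R^3$ is prestress stable. For a fixed triangulation and nearby configurations, this implies that an error $\varepsilon$ in the edge lengths moves the vertices by $O(\sqrt\varepsilon)$. The constant depends on the polytope and the triangulation.

Cohn-Vossen's problem asks for an estimate that holds for all convex surfaces and depends only on their coarse geometry; see [Pr, §1.1]. The best previous result is Volkov's [Vo]: for $n=3$, the map $f$ changes Euclidean distances by at most $C\varepsilon^{1/24}$, with $C$ depending on the diameter. Prosanov [Pr] reports that he could not reconstruct important steps of that proof, and lists the recovery of a proof as an open task. We know of no estimate for general convex hypersurfaces when $n\ge4$.

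**New results.** Let $f$ be an $\varepsilon$-isometry and $D=\operatorname{diam}K_0$, with $0<\varepsilon\le D/2$.

**Theorem 1.** *For all $x,y\in S_0$,*
$$\big||fx-fy|-|x-y|\big|\le C(n)\,D\,(\varepsilon/D)^{1/(8n-4)}.$$

For $n=3$ the exponent is $1/20$. Letting $\varepsilon\to0$ gives the theorems of Pogorelov and Borisenko, which we do not use.

**Theorem 2.** *If $K_0$ contains a ball of radius $r$, there is an isometry $T$ of $\mathbb R^n$ with*
$$\max_{x\in S_0}|fx-Tx|\le C(n,D/r)\,\sqrt{\varepsilon D}\;\log^{k(n)}(D/\varepsilon).$$

The radial extension of $f$ is then a homeomorphism $K_0\to K_1$ obeying the same kind of bound.

**The exponent $1/2$ is optimal at every polytope.** Erect a pyramid of small height $h$ over a facet. The natural piecewise affine map is $(1+Ch^2)$-bi-Lipschitz, so $\varepsilon\le Ch^2$. The distance from the apex to a vertex off that facet changes by at least $ch$.

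In particular, suppose two convex polytopes have isomorphic boundary triangulations, and the affine maps between corresponding simplices are $(1+t)$-bi-Lipschitz. After an isometry, their vertices agree up to $C(n,D/r)D\sqrt t\log^k(1/t)$. Thus, among convex surfaces, the square-root law of [CG] holds globally and independently of the triangulation, up to a logarithmic factor. We do not know whether that factor, or the dependence on $D/r$, can be removed.

**Method.** We glue the exteriors of the two bodies along $f$. On the resulting manifold, suitable Euclidean isometries define maps of degree two that preserve orientation outside a thin collar. A failure of rigidity produces three preimages. This proves Theorem 1 (§§2–3). For Theorem 2 we solve the linearized problem (§4). We then show that $fx-x$ is nearly an infinitesimal flex of the nearly convex surface $\{(x+fx)/2\}$ (§§5–6).

The mean surface goes back to Cohn-Vossen and Pogorelov. Comparing distances from corresponding base points is an idea of Sen'kin [Se]. Projective invariance of flexes is due to Darboux and Sauer. Our counting is in the spirit of the fixed point index of He and Schramm [HS].

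## 2. A counting principle

Normalize $D=1$, assume that $\varepsilon$ is small, and put $\delta=\sqrt\varepsilon$. Move the bodies so that both contain $0$ and $f$ preserves orientation. In §§2–3 the positive constants $c,C$ depend only on $n$. We write $s\approx t$ if $ct\le s\le Ct$. The symbol $\Delta$ denotes the difference of the values at two points.

Let $\pi_i$ be the nearest point projection onto $K_i$. Projecting a surrounding sphere shows that $S_0$ has bounded intrinsic diameter and is covered by $C\delta^{1-n}$ sets of $d_0$-diameter at most $\delta$.

**Lemma 2.1.** *There are $(1-\varepsilon)$-Lipschitz maps $F:(S_0,d_0)\to K_1$ and $G:(S_1,d_1)\to K_0$ with*
$$|Fx-fy|^2\le d_0(x,y)^2+C\delta^2,\qquad |Gx'-y|^2\le d_1(x',fy)^2+C\delta^2\tag{1}$$
*for $x,y\in S_0$ and $x'\in S_1$.*

*Proof.* Convex hypersurfaces have nonnegative curvature in Alexandrov's sense. So does the product of $S_0$ with a Hilbert space having orthonormal basis $(e_y)_{y\in S_0}$. By the Kirszbraun theorem of Lang and Schroeder [LS], a $1$-Lipschitz map from a subset of such a space to $\mathbb R^n$ extends to a $1$-Lipschitz map of the whole space.

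The map $(y,C\delta e_y)\mapsto fy$ is $1$-Lipschitz, since $(d_0+\varepsilon)^2\le d_0^2+2C^2\delta^2$. Extend it, restrict to $S_0\times\{0\}$, compose with $\pi_1$, and multiply by $1-\varepsilon$. This gives $F$. For $G$, start from $(fy,C\delta e_y)\mapsto y$. ∎

Form a manifold $N\cong S^{n-1}\times\mathbb R$ from the two *sheets* $N_i=\mathbb R^n\setminus K_i$ and the *collar* $S_0\times[0,1]$. The collar is attached to $N_0$ by the identity and to $N_1$ by $f$. Define a continuous map $(a,b):N\to\mathbb R^n\times\mathbb R^n$ as follows:

- on $N_0$ it is $a\mapsto(a,F\pi_0a)$;
- on $N_1$ it is $b\mapsto(G\pi_1b,b)$;
- on $\{x\}\times[0,1]$ it interpolates linearly between $(x,Fx)$ and $(Gfx,fx)$.

In these three cases the *foot* of a point is $\pi_0a$, $f^{-1}\pi_1b$, or $x$. Its *offset vector* $o$ is $a-\pi_0a$, $b-\pi_1b$, or $0$. Its *offset* is $s=|o|$. By (1), a point with foot $x$ has, up to $O(\delta)$,
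$$(a,b)=(x+o,fx),\quad(x,fx+o),\quad\text{or}\quad(x,fx).\tag{2}$$
A *fibre* over $x$ consists of $\{x\}\times[0,1]$, an outer normal ray of $K_0$ at $x$, and one of $K_1$ at $fx$. It joins the two ends of $N$.

For two points of $N$, or of $\mathbb R^n\times\mathbb R^n$, put
$$Q(P,P')=|\Delta b|^2-|\Delta a|^2.$$
If $P\ne P'$ lie in $N_0$ and $[a,a']$ misses $K_0$, then $|\Delta b|\le(1-\varepsilon)|\Delta a|$, so $Q<0$. Symmetrically, $Q>0$ for such pairs in $N_1$. To quantify this, put $\Theta=\Delta o\cdot\Delta a$ for pairs in $N_0$, and $\Theta=\Delta o\cdot\Delta b$ for pairs in $N_1$.

**Lemma 2.2.** *Always $\Theta\ge|\Delta o|^2$. If $P,P'\in N_0$ and $\Theta\le s(P)^2/4$, then $[a,a']$ misses $K_0$ and $-Q\ge\Theta$. The same holds in $N_1$, with $Q\ge\Theta$.*

*Proof.* With feet $x,x'$ we have $\Theta=|\Delta o|^2+o\cdot(x-x')+o'\cdot(x'-x)$, and each term is nonnegative. If $\Theta\le s^2/4$, then
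$$o\cdot(a'-x)=o\cdot o'-o\cdot(x-x')\ge s^2/4.$$
So $[a,a']$ lies beyond a supporting hyperplane. Parametrize its projection $\gamma$ from $x'$ to $x$ by $[0,1]$. The projection is firmly nonexpansive, so $|\gamma'|^2\le\gamma'\cdot\Delta a$. Hence
$$|\Delta b|^2\le\int_0^1|\gamma'|^2\le(x-x')\cdot\Delta a=|\Delta a|^2-\Theta.\qquad∎$$

For $R\in O(n)$ let $\Psi=a-Rb:N\to\mathbb R^n$. This map is proper. On each sheet it is locally an isometry plus a strict contraction, hence a local homeomorphism.

**Lemma 2.3.** *Let $P$ have offset $s>0$. Lift the segment from $\Psi(P)$ to $\Psi(P)+v$, starting at $P$. Suppose that $|\Delta a|+|\Delta b|\le L$ between $P$ and the lift, for as long as the offset stays in $[s/2,3s/2]$. If $L|v|<s^2/4$, then the whole segment lifts and the offset stays in that interval.*

*Proof.* As long as $\Theta\le s^2/4$, Lemma 2.2 gives $|\Delta o|\le s/2$ and
$$\Theta\le|Q|\le|\Delta a-R\Delta b|\,(|\Delta a|+|\Delta b|)\le L|v|<s^2/4.$$
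By continuity this persists. The lift therefore stays in a compact part of its sheet. ∎

Now assume $\det(-R)=-1$. Orient $N$ so that $N_0$ has the standard orientation. Then $N_1$ has the opposite one, so $\Psi$ preserves orientation on both sheets. By the contraction principle, a distant point of $\mathbb R^n$ has exactly one preimage in each sheet. Thus
$$\deg\Psi=2.$$

**Lemma 2.4.** *Let $\det(-R)=-1$, let $W\subset N$ be open, and let $0<\sigma\le L$. Put $W'=W\cap\Psi^{-1}(B(w,\sigma))$. Suppose that:*

1. *$\Psi(\partial W)$ misses $B(w,\sigma)$, and $\deg(\Psi,W,w)=k$;*
2. *$|\Delta a|+|\Delta b|\le L$ on $W'$, and $\Psi(W'\cap\text{collar})$ has volume at most $\delta L^{n-1}$;*
3. *$w$ has $k+1$ distinct preimages in $W$, of which $k$ have offset at least $\sigma$.*

*Then $\sigma\le CL(\delta/L)^{1/(4n-2)}$.*

*Proof.* Points of $B(w,\sigma)$ outside $\Psi(W'\cap\text{collar})$ have exactly $k$ preimages in $W$. Put $t=\sigma^2/(1000L)$. We may assume that $t/\delta$ is large, as otherwise the conclusion is immediate.

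Apply Lemma 2.3 to the $k$ points of large offset. Their lifts cannot cross $\partial W$, and distinct lifts remain distinct. So every point of $B(w,t)$ has $k$ preimages of offset at least $\sigma/2$.

If the remaining point has offset at least $\sigma/8$, it supplies a further preimage throughout $B(w,t)$. Otherwise, move it out along a fibre, increasing its offset by any amount in $[t/4,t/2]$. After an initial displacement $O(\delta)$, its image moves along a line at unit speed. Lemma 2.3 now supplies preimages of offset less than $\sigma/2$ throughout a tube in $B(w,t)$ of length $t/4$ and radius $t^2/(100L)$.

In either case $ct(t^2/L)^{n-1}\le\delta L^{n-1}$, which is the claim. ∎

## 3. Proof of Theorem 1

By symmetry it suffices to bound $m=|fx-fy|-|x-y|$ from above. We may assume that $m/\delta$ is large. Fix fibres over $x$ and $y$. Let $P_*\in N_0$ be the point of offset $m/2$ on the fibre over $y$, and put $q=Q(\cdot,P_*)$.

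The function $q$ is negative near one end of $N$ and positive near the other. Since $n\ge3$, the manifold $N$ is simply connected, hence unicoherent. So some connected component $\Gamma$ of $\{q=0\}$ separates the ends. The zero $P_*$ is isolated, so $P_*\notin\Gamma$.

The set $\Gamma$ meets both fibres. By (2), on the fibre over $x$ we have $q>0$ except at points of $N_0$ with offset at least $m/4$. On the fibre over $y$, the zeros other than $P_*$ lie in $N_1$ and have offset $m/2+O(\delta)$. Thus $\Gamma$ contains points $P\in N_0$ and $P'\in N_1$, both of offset at least $m/4$.

Suppose $Q(P,P')\ge0$. The function $Q(P,\cdot)$ is negative on a punctured neighbourhood of $P$. As $\Gamma$ is connected, this function vanishes somewhere on $\Gamma\setminus\{P\}$. If $Q(P,P')<0$, argue in the same way with $P'$.

Together with $P_*$, we obtain three distinct points with $Q=0$ for each pair. Two of them have offset at least $m/4$. Their $a$-coordinates and their $b$-coordinates form congruent, possibly degenerate, triangles. Since $n\ge3$, the congruence can be realized with either orientation. Hence the three points have the same image under some $\Psi$ with $\det(-R)=-1$.

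The image of the collar is covered by $C\delta^{1-n}$ balls of radius $C\delta$. Lemma 2.4 applies with $W=N$, $k=2$, $\sigma=m/4$ and $L$ a large constant. It gives $m\le C\delta^{1/(4n-2)}$. ∎

## 4. The linear problem

From now on constants may depend on $n$ and $r$. For a sufficiently small parameter $\rho$, put $\ell=\log(1/\rho)$. We write $s\lesssim t$ if $s\le C\ell^kt$ with an absolute constant $k$.

A *Killing field* is a map $x\mapsto\Omega x+v$ with $\Omega$ skew-symmetric. We use the following elementary fact.

**(K)** Let $W$ be a vector field on a set of diameter at most $C$ that contains the vertices $y_0,\dots,y_n$ of a simplex of volume at least $c$. If $|(W(x)-W(y_i))\cdot(x-y_i)|\le\eta$ for all $x$ and $i$, then $W$ is within $C\eta$ of a Killing field.

Indeed, the affine interpolant at the vertices has symmetric part $O(\eta)$. After subtracting a Killing field, $W(y_i)=O(\eta)$. Then $W(x)\cdot(y_i-y_0)=O(\eta)$ for all $i$.

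For a smooth convex hypersurface with outer unit normal $\nu$, let $z_y(x)=\nu(y)\cdot(y-x)$. This is the distance from $x$ to the tangent plane at $y$.

**Proposition 4.1.** *Let $\Sigma$ be a smooth closed convex hypersurface that encloses $B(0,r/2)$ and lies in $B(0,2)$. Let $W:\Sigma\to\mathbb R^n$ be smooth and $\rho^{-2}$-Lipschitz, and let $\eta\ge\rho$. Suppose that for all $x,y\in\Sigma$:*

1. *$z_y(x)\ge\rho^2|x-y|^2$;*
2. *$|(W(x)-W(y))\cdot(x-y)|\le\eta\,z_y(x)$ whenever $z_y(x)\le\rho^2$.*

*Then $W$ differs from a Killing field by $\lesssim\eta$.*

By (K) it suffices to bound $|\Delta W\cdot\Delta x|$ for each pair. Intersect $\Sigma$ with a three-dimensional linear subspace containing the pair, and project $W$ onto that subspace. This can only increase $z$, so the hypotheses persist. We may therefore take $n=3$ in the rest of this section.

### 4.1 A planar inequality

For Hessians, the next inequality goes back to Šverák [Šv]. Related inequalities appear in the recent work on Iwaniec's conjecture [A+, Gu]. The proof uses an obstacle decomposition of the kind studied in [BS].

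**Lemma 4.2.** *Let $Y$ be a smooth vector field on $\mathbb R^2$ whose symmetric gradient $E$ is negative definite outside a compact set. Then*
$$\int_{\{E>0\}}\det E\le\int_{\{\det E<0\}}|\det E|.$$

*Proof.* Replacing $Y(\xi)$ by $Y(\xi)-\kappa\xi$ and letting $\kappa\downarrow0$ at the end, we may assume $\operatorname{tr}E\le-\kappa$ outside a disc $B$.

On a much larger disc, solve the obstacle problem with zero boundary values [KS]. This gives the least $g\ge0$ with $\operatorname{tr}(E+\nabla^2g)\le0$. It lies in $W^{2,2}$, and equality holds on $\mathcal O=\{g>0\}$. The function $g$ has compact support. To see this, compare it with the compactly supported radial potential of $\alpha1_B-\kappa1_{B'}$, where $\alpha$ is large and the concentric disc $B'$ is chosen to make the total mass zero.

The matrix $\operatorname{cof}\nabla^2g$ is symmetric and divergence free, and $\int\det\nabla^2g=0$. Therefore
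$$\int\big(\det(E+\nabla^2g)-\det E\big)=0.$$
Off $\mathcal O$ we have $\nabla^2g=0$ almost everywhere. On $\mathcal O$ the symmetric matrix $E+\nabla^2g$ is trace free, so its determinant is nonpositive. Hence $\int_{\mathcal O}\det E\le0$. Finally, $\mathcal O$ contains $\{\operatorname{tr}E>0\}$ up to a null set. ∎

### 4.2 Good base points

**Lemma 4.3.** *For every unit vector $e$ there is $y\in\Sigma$ with $|\nu(y)-e|\le C/\ell$ and*
$$z_x(y)\lesssim z_y(x)+\rho^2\qquad\text{for all }x\in\Sigma.\tag{3}$$

*Proof.* Let $\mathbb D$ be the closed unit disc of $e^\perp$. Let $u(q)$ be the support function of $\Sigma$ at $e+q$. For $p,q\in\mathbb D$ put
$$\beta_p(q)=u(q)-u(p)-\nabla u(p)\cdot(q-p),\qquad \mathcal S(p,t)=\{q\in\mathbb D:\beta_p(q)\le t\}.$$
If $y,x$ have normals along $e+p,e+q$, then $\beta_p(q)\approx z_x(y)$ and $\beta_q(p)\approx z_y(x)$.

Put $\kappa=\ell^{-2}$ and $\Lambda=\ell^{100}$. Let $E$ be an ellipse centred at $0$, with norm $|\cdot|_E$. Call $(p,E)$ *$t$-admissible* if $p+E\subset\mathbb D$ and $\beta_p(p+v)\le t|v|_E^2$ for $v\in E$. Call it *balanced* if also $\mathcal S(p,t)\subset p+\Lambda E$.

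*A move.* Suppose that $(p,E)$ is $t$-admissible but not balanced. Let $J$ be the John ellipse of $\mathcal S=\mathcal S(p,t)$, translated to $0$. The set $p+\kappa(\mathcal S-p)$ contains some $q_0+\kappa J$, on which $0\le\beta_p\le\kappa t$. Let $p'$ maximize $\beta_p(q)-5\kappa t|q-q_0|^2_{\kappa J}$ there. Then $|p'-q_0|^2_{\kappa J}\le1/5$. With $E'=\kappa J/3$ we obtain:

- $(p',E')$ is $t$-admissible, and $p'\in p+\kappa(\mathcal S-p)$;
- $E'\supset\kappa E/6$, and $\operatorname{area}E'\ge c\kappa^2\Lambda\operatorname{area}E\ge\Lambda^{1/2}\operatorname{area}E$;
- the affine function $\beta_{p'}-\beta_p$ is $O(t)$ on $\mathcal S$, and hence $O(t(1+|q-p|_E))$ at every $q$.

*Iteration.* The same maximization on $\kappa\mathbb D$ gives a balanced $t_0$-admissible pair $(p_0,E_0)$ with $|p_0|\le\kappa$. Here $t_0$ is a constant exceeding $2\sup\beta$. Put $t_k=\Lambda^{-10k}t_0$.

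Given a balanced $t_k$-admissible pair $(p_k,E_k)$, put $\mathcal S_k=\mathcal S(p_k,t_k)$. Stage $k$ starts from the $t_{k+1}$-admissible pair $(p_k,\Lambda^{-5}E_k)$ and makes moves until it reaches a balanced pair $(p_{k+1},E_{k+1})$.

We claim that each stage has fewer than 25 moves, and that all sections $\mathcal S$ occurring in stages $j\ge k$ lie in $\mathcal S_k$. Argue by induction on the moves. During the first 25 moves of stage $j$, all ellipses contain $(\kappa/6)^{25}\Lambda^{-5}E_j\supset\Lambda^{-6}E_j$. Each such move therefore changes $\beta$ on $\mathcal S_k$ by at most
$$Ct_{j+1}\Lambda^{1+6(j+1-k)}=C\Lambda^{1-4(j+1-k)}t_k.$$
These changes sum to less than $t_k/4$. For the current point $p$, the convex set $\mathcal S(p,t_k/2)$ thus meets $\mathcal S_k$ but not $\{\beta_{p_k}=t_k\}$. Consequently
$$\mathcal S(p,t_k/2)\subset\mathcal S_k\subset\mathcal S(p,2t_k).\tag{4}$$
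Twenty-five moves in stage $j$ would give an ellipse in $\mathcal S_j$ of area at least $\Lambda^{5/2}\operatorname{area}E_j$. This contradicts balance, and the claim follows.

Let $p$ be the point reached after $\lceil\ell\rceil$ stages. There were $O(\ell)$ moves, each by the fraction $\kappa$. Hence $|p|\le C/\ell$ and $p\in\frac12(p_k+\mathcal S_k)$. In particular $p+E_k/2\subset\mathcal S_k$.

*Conclusion.* Suppose $t=\beta_p(q)\ge\rho^2$. Choose $k$ with $t_{k+1}<2t\le t_k$. By (4), $q-p\in2\Lambda E_k\subset2\Lambda^{19}E_{k+3}$. Put $\lambda=4\Lambda^{19}$ and $g(\sigma)=\beta_p(p+\sigma(q-p))$. By (4) again,
$$g(1/\lambda)\le2t_{k+3}\le4\Lambda^{-20}t\le t/(2\lambda).$$
Convexity gives $\beta_q(p)=g'(1)-g(1)\ge t/(2\lambda)$. This proves (3), for the point $y$ corresponding to $p$, whenever the angle between $\nu(x)$ and $\nu(y)$ is at most $\pi/8$.

For larger angles, take $x'$ with $\nu(x')$ at angle $\pi/8$ from $\nu(y)$, on a shortest arc towards $\nu(x)$. Then $\nu(x)=\alpha\nu(x')-\alpha'\nu(y)$ with $0\le\alpha\le C$ and $0<\alpha'\le C$. The support inequalities at $x$ and $x'$ give $z_y(x')\le z_y(x)$ and $z_x(y)\le\alpha z_{x'}(y)+\alpha'z_y(x)$. So (3) holds in general. ∎

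### 4.3 Proof of Proposition 4.1

Fix $y$ satisfying (3). Choose coordinates with $y=0$ and third coordinate $z=z_y$. Subtract a constant so that $W(y)=0$. Parametrize $\Sigma\setminus\{y\}$ by
$$x=(\xi,1)/U(\xi),\qquad\xi\in\mathbb R^2.$$
Put $p=z_x(y)$. Then $z=1/U$ and $\nu(x)/p=(\nabla U,\,U-\xi\cdot\nabla U)$. The second fundamental form is therefore
$$\mathrm{II}=d\nu\cdot dx=pz\,\nabla^2U.$$
Define
$$w=W\cdot(\xi,1)=(W\cdot x)/z,\qquad Y_0=w\nabla U-U\,(W_1,W_2).$$
Differentiation gives
$$\operatorname{sym}\nabla Y_0=w\nabla^2U-U^2\,dW\cdot dx.$$
Hypothesis 2 implies $|dW\cdot dx|\le\eta\,\mathrm{II}$. So, as a quadratic form, the last term is bounded by $\eta(p/z)\nabla^2U$. On $\{U\le2\rho^{-2}\}$, (3) bounds it by $\eta_1\nabla^2U$, where $\eta\le\eta_1\lesssim\eta$. On $\{U\ge\rho^{-2}\}$, hypothesis 2 gives $|w|\le\eta$. Also $\sup p/z$ is finite, because $\Sigma$ is smooth and positively curved.

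For $t\ge3\eta_1$ choose a smooth convex function $\chi$ with $\chi'=t$ below $\rho^{-2}$ and $\chi'$ sufficiently large above $2\rho^{-2}$. Let $E$ be the symmetric gradient of $Y_0-\nabla(\chi\circ U)$. It is negative definite on $\{U\ge\rho^{-2}\}$. Elsewhere its eigenvalues relative to $\nabla^2U$ lie within $\eta_1$ of $w-t$. With $d\mu=\det\nabla^2U\,d\xi$, Lemma 4.2 gives
$$4\eta_1^2\,\mu\{w>t+3\eta_1\}\le\eta_1^2\,\mu\{w>t-\eta_1\}.\tag{5}$$

The sets in (5) lie in $\{z\ge\rho^2\}$. There hypothesis 1 gives $|\nabla U|\le1/p\le\rho^{-6}$ and $\nabla^2U\ge\rho^CI$. We also have $|\nabla w|\le\rho^{-C}$ there. Hence $\mu\{w>2\eta_1\}\le\pi\rho^{-12}$. On the other hand, if $t\ge2\eta_1$ and $\sup w>t+\eta_1$, then $\{w>t\}$ contains a disc of radius $\rho^C$, and so has measure at least $\rho^{C'}$.

Iterating (5) now gives $\sup w\le C\eta_1\ell$. The same holds for $-w$. Thus
$$|(W(x)-W(y))\cdot(x-y)|\lesssim\eta\qquad\text{for all }x\in\Sigma.$$

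Return to the original coordinates. By Lemma 4.3, the convex hull of the points $y$ satisfying (3) contains $B(0,r/4)$. Four of them therefore span a simplex of volume at least $c$, and (K) finishes the proof. ∎

## 5. The mean surface

Assume $B(0,r)\subset K_0\subset B(0,1)$. Move $K_1$ by an isometry so as to minimize
$$M=\max|V|,\qquad V(x)=fx-x.$$
A map of a set of diameter one that distorts Euclidean distances by at most $m\le1$ is within $C\sqrt m$ of an isometry [ATV, Theorem 2.2]. By Theorem 1 we may therefore assume that $M$ is small. Then $K_1\supset B(0,r/2)$, the map $f$ preserves orientation, and both path metrics are comparable to the Euclidean one. We may also assume $M\ge\delta$. Put
$$\rho=M(\delta/M)^{1/(4n-2)}\in[\delta,M].$$
**It suffices to prove $M\lesssim\rho$**, since this gives $M\le C\delta\log^{k(n)}(1/\delta)$.

Write $X_\lambda(x)=x+\lambda V(x)$ and $X=X_{1/2}$. The *mean surface* is $\mathcal X=X(S_0)$.

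### 5.1 The mean surface does not collapse

**Lemma 5.1.** *For $x,y\in S_0$ and $0\le\lambda\le1/2$,*
$$|V(x)-V(y)|\le C|X_\lambda(x)-X_\lambda(y)|+C\rho.$$

*Proof.* Put $m=|\Delta V|\le2M$. Suppose that $m/\rho$ is large and $|\Delta X_\lambda|\le c_0m$ with $c_0$ small. Then $|x-y|\approx m$ and $|fx-fy|\le2m$.

*A pair with $Q=0$.* Choose $x_c\in B(0,r/4)$ so that $e=(x-x_c)/|x-x_c|$ satisfies $|e\cdot\Delta V|\ge cm$. All outer unit normals of $K_0$ at $x,y$, and of $K_1$ at $fx,fy$, satisfy $e\cdot\nu\ge c$.

Fix fibres over $x$ and $y$. On each, the *level* $e\cdot(a-b)$ is piecewise linear and strictly monotone on the two rays. The two collar segments occur at levels at least $cm$ apart. So the pairs $(P,P')$ of equal level, one point on each fibre, form a path. In every such pair, one offset is at least $cm$.

Consider the level $-e\cdot V(x)+C_0m$ with $C_0$ large. Both points lie in $N_0$, with offsets $\approx C_0m$. A point of $[a,a']$ has the form $\bar x+\bar o$, with $\bar x\in[x,y]$ and $\bar o\in[o,o']$. For $\zeta\in K_0$,
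$$\bar o\cdot(\zeta-\bar x)\le CC_0m^2<(e\cdot\bar o)^2\le|\bar o|^2.$$
So $[a,a']$ misses $K_0$, and $Q<0$. Similarly $Q>0$ at the level $-e\cdot V(x)-C_0m$.

In between there is a pair with $Q=0$ and offsets $O(m)$. For it, $u=\Delta a$ and $u'=\Delta b$ satisfy $|u|=|u'|\le Cm$ and $e\cdot u=e\cdot u'$. By (2) and convexity,
$$u\cdot(x-y)\ge|x-y|^2-C\delta m,\qquad u'\cdot(fx-fy)\ge|fx-fy|^2-C\delta m.$$
Thus $u\cdot\Delta X_\lambda\ge cm^2-Cm|u-u'|$. For small $c_0$ this forces $|u-u'|\ge cm$.

Define $R$ as follows. It fixes $e$, rotates a plane in $e^\perp$ so that $Ru'=u$, and equals $-I$ on the remaining directions. Then $\det(-R)=-1$, $\Psi(P)=\Psi(P')$, and $|(I-R)v|\ge c|v|$ on $e^\perp$.

*Localization.* Consider any point of $N$, with foot $x_c+v$ and offset $s$. Up to $O(M)$, the vector $\Psi-(I-R)x_c$ equals $(I-R)v+o$ on $N_0$ and the collar, and $(I-R)v-Ro$ on $N_1$. Its scalar product with $v$, respectively $-Rv$, is at least
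$$\tfrac12|(I-R)v|^2+cs-CM.\tag{6}$$

Let $W=\{e\cdot v>0\}\subset N$. It contains $P$ and $P'$. By (6), $\Psi(\partial W)$ stays at distance at least $c$ from the line $(I-R)x_c+\mathbb Re$. A distant point of this line has two preimages, whose feet nearly maximize and nearly minimize $e\cdot v$. Exactly one of them lies in $W$. So $\Psi|_W$ has degree one near the line.

We have $w=\Psi(P)=(I-R)x_c+O(M)$. If a point of $W$ maps into $B(w,M)$, then (6) gives $s=O(M)$. It follows that $(I-R)v=O(M)$, so the foot is within $CM$ of $x$. This part of $S_0$ is covered by $C(M/\delta)^{n-1}$ sets of diameter $\delta$.

Lemma 2.4 now applies with $k=1$, $\sigma=cm$ and $L=CM$. It gives $m\le C\rho$, a contradiction. ∎

### 5.2 Two monotone fields

Define, coordinate by coordinate,
$$v_\lambda(A)=\min_x\big(V(x)+C|A-X_\lambda(x)|\big),\qquad A\in\mathbb R^n.$$
These fields are uniformly Lipschitz. By Lemma 5.1, $v_\lambda(X_\lambda(x))=V(x)+O(\rho)$. By Gronwall's inequality, their flow at time $1/2$ is a $C$-bi-Lipschitz, orientation-preserving homeomorphism $\Phi$ of $\mathbb R^n$ with $|\Phi-X|\le C\rho$ on $S_0$.

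Put $H=\Phi(K_0)$, $h=\operatorname{dist}(\cdot,H)$, and $\mathcal O=\{h>C_1\rho\}$ with $C_1$ large. Then $H\supset B(0,r/2)$. For $t\ge\rho$, every point of $\mathcal X$ is within $Ct$ of a point with $h\ge t$.

The mean map $(a+b)/2$ is a local homeomorphism on each sheet and preserves the standard orientation there. Its boundary values are within $C\rho$ of $\Phi|_{S_0}$. The number of preimages of a point in a sheet is one minus the winding number of those boundary values. Therefore:

- each $A\in\mathcal O$ has exactly one *lift* $P_i(A)\in N_i$, which depends continuously on $A$;
- points of $H$ at distance at least $C\rho$ from $\partial H$ have no lift.

Let $V_i(A)$ be the value of $b-a$ at $P_i(A)$, let $s_i(A)$ be its offset, and put $Z=V_1-V_0$. We have
$$Q(P_i(A),P_i(A'))=2\,\Delta V_i\cdot\Delta A.\tag{7}$$
Hence $V_1$, $-V_0$ and $Z$ are strictly monotone along segments in $\mathcal O$. For example, $\Delta Z\cdot\Delta A>0$.

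We claim that for $A\in\mathcal O$ and any $x\in S_0$,
$$s_0(A)\approx s_1(A)\approx|Z(A)|\approx h(A),\qquad (a,b)(P_i(A))=(x,fx)+O(|A-X(x)|).\tag{8}$$
By (2), a point with foot $x_i$ has mean $X(x_i)+o/2+O(\delta)$. So $h\le s_i$. Next apply Lemma 2.3 with $R=-I$. By Lemma 5.1 we may take $L=Cs_i$, so all of $B(A,cs_i)$ has lifts. Every point of $H$ is within $C\rho$ of a point with no lift. Hence $s_i\le Ch$. Lemma 5.1 now gives the second part of (8), and so $|Z|\le Ch$. Finally, $Z=2(a(P_0)-a(P_1))$ with $a(P_1)\in K_0$, so $|Z|\ge2s_0$.

Let $A'\in B(0,r/2)$, and follow the segment from $A\in\mathcal O$ towards $A'$ until it leaves $\mathcal O$. Monotonicity and (8) give $Z(A)\cdot(A-A')\ge-C\rho|A-A'|$. Consequently, if $|A|\le3$ and $h(A)\ge C_2\rho$ with $C_2$ large,
$$Z(A)\cdot(A-A'')\approx h(A)\qquad\text{for all }A''\in B(0,r/4).\tag{9}$$
By monotonicity, the rays from $A$ in the directions $A-A''$ never leave $\mathcal O$. They fill a cone of angle at least $c$. This has the following consequence.

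**(R)** If two points on a ray from $0$ are both within $t$ of $\mathcal X$, where $\rho\le t\le c$, then they are within $Ct$ of each other.

Indeed, such a cone has its vertex within $Ct$ of the inner point. If the points are at distance $d$, the cone contains a ball of radius $cd-Ct$ about the outer point.

### 5.3 The mean surface is nearly convex

We first note a chord estimate.

**(C)** Let $x,y\in S_i$. If the segment $[x,y]$, extended by half its length at each end, stays within a small distance $\tau$ of $S_i$, then $d_i(x,y)^2\le|x-y|^2+C\tau^2$.

The gauge of $K_i$ is convex and equals $1+O(\tau)$ on the extended segment. So its derivative along $[x,y]$, parametrized by $[0,1]$, is $O(\tau)$. The radial projection $\gamma$ of $[x,y]$ therefore has $\gamma'=y-x+O(\tau)$. The error has mean zero, so $\int|\gamma'|^2=|x-y|^2+O(\tau^2)$.

**Lemma 5.2.** *If $C_3\rho\le h(A)\le c$, with $C_3$ large, then*
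$$Z(A)\cdot(B-A)\le C\ell\,h(A)^2\qquad\text{for all }B\in\mathcal X.$$

*Proof.* If $[A,B]$ meets $B(0,r/4)$, the left side is negative by (9). Otherwise put $e(\sigma)=B+\sigma(A-B)$ for $\sigma\in[0,1]$, and $\tau=Z(A)\cdot A\approx h(A)$.

By monotonicity and (8), the ray through $e(\sigma)$ contains a unique point $A_\sigma=e(\sigma)/v(\sigma)$ of $\mathcal O$ with $Z(A_\sigma)\cdot e(\sigma)=\tau$. It depends continuously on $\sigma$. We have $h(A_\sigma)\approx\tau$, $v\approx1$ and $A_1=A$. By (R), $A_0=B+O(\tau)$.

Define the bounded function $p(\sigma)=v(\sigma)Z(A_\sigma)\cdot(A-B)/\tau$. Direct substitution gives
$$Z(A_\sigma)\cdot(A_\sigma-A_{\sigma'})=\frac{\tau}{v(\sigma)v(\sigma')}\big[v(\sigma')-v(\sigma)-p(\sigma)(\sigma'-\sigma)\big].\tag{10}$$
Adding the same identity with $\sigma$ and $\sigma'$ exchanged gives $\Delta Z\cdot\Delta A=\tau\,\Delta p\,\Delta\sigma/(v(\sigma)v(\sigma'))$. So $p$ is nondecreasing.

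*Claim.* There is a constant $\theta>0$ such that, on any interval with $\Delta p\,\Delta\sigma\le\theta\tau$,
$$\Delta v=p(\text{left endpoint})\,\Delta\sigma+O(\tau).\tag{11}$$

Compare the lifts of the left endpoint with those of a point moving through the interval. Let $\Theta_i,Q_i$ refer to the sheet $N_i$. As long as Lemma 2.2 applies on both sheets, (7) gives
$$\Theta_0+\Theta_1\le-Q_0+Q_1=2\,\Delta Z\cdot\Delta A\le C\theta\tau^2.$$
For small $\theta$, continuity shows that the lemma applies throughout.

Let $(a,b)$ and $(a',b')$ be the $N_0$-lifts of the endpoints, and let $(a_\lambda,b_\lambda)$, $0\le\lambda\le1$, interpolate them linearly. The segment $[a,a']$ misses $K_0$ and lies within $C\tau$ of it. Also $|\Delta a|^2-|\Delta b|^2\le C\tau^2$. Put $x_\lambda=\pi_0a_\lambda$. The path $Fx_\lambda$ is $|\Delta a|$-Lipschitz, so
$$|Fx_\lambda-b_\lambda|^2\le\lambda(1-\lambda)\big(|\Delta a|^2-|\Delta b|^2\big)\le C\tau^2.$$
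Thus $(x_\lambda,fx_\lambda)=(a_\lambda,b_\lambda)+O(\tau)$ for all $\lambda$.

Let $A_*=A_{\sigma_*}$ lie on the ray through the midpoint of the two endpoints. By (R), it is within $C\tau$ of that midpoint. By (8), both of its lifts are $(a_{1/2},b_{1/2})+O(\tau)$.

Take $\lambda=1/4$ or $3/4$, and put $Y=(x_\lambda,fx_\lambda)$. Write the $N_0$-lift of $A_*$ as $(x+o,Fx)$. By (1) and (C),
$$|Fx-fx_\lambda|^2\le|x-x_\lambda|^2+C\tau^2\le|x+o-x_\lambda|^2+C\tau^2.$$
So $Q(P_0(A_*),Y)\le C\tau^2$. In the same way $Q(P_1(A_*),Y)\ge-C\tau^2$. Subtracting,
$$Z(A_*)\cdot(A_*-X(x_\lambda))\ge-C\tau^2.$$
The two vectors $A_*-X(x_\lambda)$ are $\pm\Delta A/4+O(\tau)$. Hence $|Z(A_*)\cdot\Delta A|\le C\tau^2$. Now (10), applied between $\sigma_*$ and each endpoint, gives $\Delta v=p(\sigma_*)\Delta\sigma+O(\tau)$. This proves (11).

*Summation.* Partition $[0,1]$ by $0=\sigma_0<\dots<\sigma_m=1$ so that
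$$(p(\sigma_{j+1})-p(\sigma_j))(\sigma_{j+1}-\sigma_j)=\theta\tau,$$
allowing "$\le$" on the last interval. Since $p$ is bounded, the other intervals have length at least $c\tau$. By (11) and summation by parts,
$$v(0)-v(1)+p(1)\ge-C\tau+\sum_{j<m-1}\tau\Big(\frac{\theta\sigma_{j+1}}{\sigma_{j+1}-\sigma_j}-C\Big).$$
A term is negative only if $\sigma_j\le(1-c)\sigma_{j+1}$. This happens at most $C\ell$ times. So the right side is at least $-C\ell\tau$. Identity (10) with $\sigma=1$ and $\sigma'=0$ completes the proof. ∎

## 6. Proof of Theorem 2

Let $K=\operatorname{conv}\mathcal X$, with gauge $j$. Every point of $\mathcal X$ is within $C\rho$ of a point $A$ to which Lemma 5.2 applies. It is therefore within $C\ell\rho$ of $\partial K$. Moreover, $\mathcal X$ meets every ray from $0$, and $H$ lies within $C\rho$ of $K$.

Put $\rho_1=C_4\ell\rho$ with $C_4$ large, and $K^+=\{j<1+10\rho_1\}$. If $A\in K^+$ and $j(A)\ge1+7\rho_1$, then $h(A)\approx\rho_1$. By Lemma 5.2 and (8),
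$$Z(A)\cdot(B-A)\lesssim\rho^2\qquad\text{for all }B\in K^+.\tag{12}$$

*A smooth convex surface.* We use the universal self-concordant barrier of $K^+$ [NN, Chapter 2]. It is a smooth convex function $\phi$ on $K^+$. The norms $|u|_A^2=\nabla^2\phi(A)(u,u)$ and the ellipsoids $E_A(t)=\{A+u:|u|_A<t\}$ have the following properties:

- $E_A(1)\subset K^+$;
- on $E_A(t)$, $t<1$, the norms differ from $|\cdot|_A$ by a factor of at most $(1-t)^{-1}$;
- $\nabla\phi(A)\cdot(B-A)\le C(n)$ for $B\in K^+$;
- $|u|_A\le C(n)$ if $A\pm u\in K^+$.

Normalize $\phi(0)=0$. On $\{j\le1+9.5\rho_1\}$ the third property gives $|\nabla\phi|\le C/\rho_1$ and $|\phi|\le C\ell$. Let $\tilde j$ be a mollification of $j$ with $|\tilde j-j|\le\rho$, and put
$$\psi=\tilde j-1-9\rho_1+\rho\phi,\qquad\Sigma=\{\psi=0\}.$$
Then $\Sigma$ is a smooth convex hypersurface on which $|j-1-9\rho_1|<\rho_1/2$ and $|\nabla\psi|\le C$. For $x,y\in\Sigma$,
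$$z_y(x)=\frac{\psi(x)-\psi(y)-\nabla\psi(y)\cdot(x-y)}{|\nabla\psi(y)|}\ge c\rho\min\{|x-y|_y^2,1\}\ge\rho^2|x-y|^2.\tag{13}$$

*A smooth approximate flex.* Let $A\in\Sigma$. By convexity of $j$ and symmetry of $E_A(1)$, we have $j\ge1+7\rho_1$ on $E_A(1)$. So (12) gives $|Z\cdot u|\lesssim\rho^2|u|_A$ on $E_A(1/2)$. For any two points of $E_A(1/2)$, monotonicity gives
$$0\le\Delta V_1\cdot\Delta A\le\Delta Z\cdot\Delta A\lesssim\rho^2.$$
Make this ellipsoid a unit ball by a linear change of coordinates, transforming vector fields by the inverse transpose. Then (K) yields a Killing field $k_A$ with
$$|(V_1-k_A)\cdot u|\lesssim\rho^2|u|_A\quad\text{on }E_A(1/2).\tag{14}$$

The metric $|\cdot|_A$ is slowly varying. So there is a smooth partition of unity $(\chi_i)$ on $K^+$, subordinate to small ellipsoids of bounded overlap, with $|d\chi_i(u)|\le C|u|_A$ [Hö, §1.4]. Let $\mathcal U=\bigcup_{A\in\Sigma}E_A(c)$. Each support meeting $\mathcal U$ lies in some $E_{A_i}(1/2)$ with $A_i\in\Sigma$.

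On $\mathcal U$ put $W=\sum\chi_ik_{A_i}$. Since $\sum d\chi_i=0$, (14) gives
$$|dW(u)\cdot u|=\Big|\sum d\chi_i(u)\,(k_{A_i}-V_1)\cdot u\Big|\lesssim\rho^2|u|_A^2.\tag{15}$$
The ellipsoids contain Euclidean balls of radius $c\rho$, and $V_1$ is bounded on them. Hence $|W-V_1|\lesssim\rho$ and $|dW|\lesssim\rho^{-1}$.

If $x,y\in\Sigma$ and $z_y(x)\le\rho^2$, then (13) puts $[x,y]$ inside $E_y(c)$. Integrating (15) along this segment gives
$$|(W(x)-W(y))\cdot(x-y)|\lesssim\rho^2|x-y|_y^2\lesssim\rho\,z_y(x).$$

*Conclusion.* Proposition 4.1 applies with $\eta\lesssim\rho$. On $\Sigma$, the field $W$ therefore differs by $\lesssim\rho$ from a Killing field $A\mapsto\Omega A+v$, and $\Omega$ is bounded.

Each $X(x)$ is within $C\rho_1$ of a point $A\in\Sigma$, and $V_1(A)=V(x)+O(\rho_1)$ by (8). Hence
$$\Big|fx-x-\tfrac12\Omega(x+fx)-v\Big|\lesssim\rho\qquad(x\in S_0).$$
The map
$$Tx=(I-\Omega/2)^{-1}\big((I+\Omega/2)x+v\big)$$
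is an isometry, and $\|(I-\Omega/2)^{-1}\|\le1$. So $|fx-Tx|\lesssim\rho$ on $S_0$. By minimality, $M\lesssim\rho$, which is what remained to be shown. ∎

## References

[A+] A. Agazzi, K. Astala, R. Bañuelos et al., *Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling–Ahlfors transform*, arXiv:2609.28311.

[ATV] P. Alestalo, D. A. Trotsenko, J. Väisälä, *Isometric approximation*, Israel J. Math. 125 (2001), 61–82.

[Bo] A. A. Borisenko, *Rigidity of convex hypersurfaces in multidimensional spaces of constant curvature*, arXiv:2406.15761.

[BS] *The Brézis–Strauss decomposition and its applications*, arXiv:2612.06870.

[CG] R. Connelly, S. J. Gortler, *Prestress stability of triangulated convex polytopes and universal second-order rigidity*, arXiv:1510.04185.

[Gu] A. Guerra, *Quasiconvexity of the Burkholder function on symmetric matrices*, arXiv:2608.23388.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

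[HS] Z.-X. He, O. Schramm, *Fixed points, Koebe uniformization and circle packings*, Ann. of Math. 137 (1993), 369–406.

[KS] D. Kinderlehrer, G. Stampacchia, *An Introduction to Variational Inequalities and Their Applications*, Academic Press, 1980.

[LS] U. Lang, V. Schroeder, *Kirszbraun's theorem and metric spaces of bounded curvature*, Geom. Funct. Anal. 7 (1997), 535–560.

[NN] Yu. Nesterov, A. Nemirovskii, *Interior-Point Polynomial Algorithms in Convex Programming*, SIAM, 1994.

[Po] A. V. Pogorelov, *Extrinsic Geometry of Convex Surfaces*, Amer. Math. Soc., 1973.

[Pr] R. Prosanov, *Rigidity of compact Fuchsian manifolds with convex boundary*, arXiv:2007.14334.

[Se] E. P. Sen'kin, *Bending of convex surfaces*, J. Soviet Math. 14 (1980), 1287–1305.

[Šv] V. Šverák, *New examples of quasiconvex functions*, Arch. Rational Mech. Anal. 119 (1992), 293–300.

[Vo] Yu. A. Volkov, *An estimate for the deformation of a convex surface in dependence on the variation of its intrinsic metric*, Ukrain. Geom. Sb. 5–6 (1968); English translation in A. D. Alexandrov, *Convex Polyhedra*, Springer, 2005.
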